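# Nonlinearity and $|\ln\hbar|$ time scales in quantized Anosov maps on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study coherent states evolved under the quantization of an arbitrary smooth symplectic Anosov map of the two-torus. Let $N=1/(2\pi\hbar)$ and let $\gamma$ be the Lyapounov exponent. The state follows the orbit of its centre until the time $\tau$ at which the expansion along that orbit reaches $\sqrt N$. It then equidistributes, and stays equidistributed until $\tau+(1-\epsilon)\ln N/\gamma$. For cat maps this bound is optimal. We prove that every map which is not smoothly conjugate to a cat map goes past it: equidistribution lasts until $\tau+(1+\delta)\ln N/\gamma$, for some $\delta>0$. For typical centres this is beyond $\frac32\ln N/\gamma$, the time at which the windings of the state begin to interfere.

## 1. Introduction

A coherent state evolved under a chaotic quantum map is expected first to follow a classical orbit and then to spread uniformly over phase space. Bonechi and De Bièvre [BDB1] proved this for the cat maps. With
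$$T_N=\frac{\ln N}{\gamma},$$
they obtained localization for $t<(\frac12-\epsilon)T_N$ and equidistribution for $(\frac12+\epsilon)T_N<t<(1-\epsilon)T_N$. They expected the same for perturbed cat maps. They also showed that equidistribution can break down at $\frac32T_N$, and related this to the windings of the state being only $\hbar$ apart at that time.

In this paper we treat all smooth symplectic Anosov maps of $\mathbb T^2$, and show that the breakdown at $\frac32T_N$ can occur only for maps smoothly conjugate to linear ones. The map is fixed, and there is no average over $N$ or over the initial point.

Let $\Phi$ be a $C^\infty$ symplectic Anosov diffeomorphism of $\mathbb T^2$, homotopic to $A\in{\rm SL}_2(\mathbb Z)$. We call $\Phi$ *nonlinear* if it is not $C^\infty$-conjugate to $A$. It suffices that one periodic orbit have a Lyapounov exponent different from that of $A$. An example is $\Phi(q,p)=A(q,p+k\sin2\pi q)$ for any small $k\ne0$.

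Let $J_t(x)$ be the expansion of $\Phi^t$ along the unstable direction at $x$, and set
$$\gamma=\int_{\mathbb T^2}\ln J_1\,dx,\qquad \tau=\tau(x_0,N)=\min\{t\ge0: J_t(x_0)\ge\sqrt N\}.$$
Let $V_\kappa$ be the quantization of $\Phi$ on ${\cal H}_N(\kappa)$ (Section 4.1). Let $\psi_0$ be the coherent state centred at $x_0$ with a fixed normalized Schwartz profile, for instance a Gaussian. Put
$$O_f[t,N](x_0)=\langle V_\kappa^t\psi_0|\,Op_\kappa(f)\,V_\kappa^t\psi_0\rangle,$$
with either the Weyl or the anti-Wick quantization.

**Theorem 1.1.** *Let $f\in C^\infty(\mathbb T^2)$ and $K_N\to\infty$. The following limits hold as $N\to\infty$, uniformly in $x_0\in\mathbb T^2$ and in $t$ in the range indicated.*

*(i) For $0\le t\le\tau-K_N$, one has $O_f[t,N](x_0)-f(\Phi^tx_0)\to0$.*

*(ii) For every $\epsilon>0$ and $\tau+K_N\le t\le\tau+(1-\epsilon)T_N$, one has*
$$O_f[t,N](x_0)\to\int_{\mathbb T^2}f(x)\,dx.\tag{1.1}$$

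*(iii) If $\Phi$ is nonlinear, there is $\delta>0$, depending only on $\Phi$, such that (1.1) holds for*
$$\tau+K_N\le t\le\tau+(1+\delta)T_N.$$

For almost every $x_0$ one has $\tau/T_N\to\frac12$. For a nonlinear map, equidistribution then holds from $(\frac12+\epsilon)T_N$ to $(\frac32+\delta-\epsilon)T_N$. The proof also gives the shape of the transition at $\tau$; see (4.6).

The hypothesis in (iii) cannot be dropped. Along suitable sequences of $N$, the quantized cat maps have period $2T_N+O(1)$ ([BDB1, §3.2], [FNDB], [FN, §5.2]). Applying (i) to $A^{-1}$ shows that the state is then localized again from $(\frac32+\epsilon)T_N$ up to the period.

The mechanism is as follows. At time $\tau+n$ the state lies on an unstable arc of length about $e^{\gamma n}$. While $n<T_N$, its windings are much more than $\hbar$ apart, so they are orthogonal and classical mixing applies. At $n\approx T_N$, neighbouring windings produce interference terms of the form
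$$\int e^{i\varphi(x)/\hbar}\,b(x)\,f(\Phi^nx)\,dx.$$
For a cat map, $\varphi$ is linear and $f\circ\Phi^n$ is a sum of pure frequencies, so these integrals can be of order one. For a nonlinear map the local frequencies are spread out, and we show that each integral is $O(\hbar^{\delta_0})$. This gain pays for the number of interfering pairs during a further time $\delta T_N$.

The closest earlier result for nonlinear maps that we know of is due to Bouclet and De Bièvre [BoDB]. They combined an Egorov theorem with mixing estimates to treat small perturbations of cat maps, in a window whose ends approach $\frac12T_N$ and $\frac23T_N$ as the perturbation vanishes. For linear maps, more general localized states were studied in [BDB2, FN], and we claim no novelty for (i) and (ii) in that case. Schubert [Sc1] proved equidistribution of Lagrangian states in negative curvature on a logarithmic time scale. Semiclassical approximations of wave functions and traces are known for longer times [Sc2, Fa], but they do not by themselves bound the interference terms. The passage from a coherent state to a WKB state is studied in [SVT, Ta].

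Several of our tools are borrowed. Superpositions of coherent states along a curve go back at least to Paul and Uribe [PU]. The functions $Z_x$ of Section 3 are a version of the templates of Tsujii and Zhang [TZ]. Leclerc [Le] used such templates to prove non-concentration and Fourier decay for nonlinear area-preserving Axiom A maps. Proposition 3.1 is a variant of his estimate for individual pairs of leaves, and we prove it directly. The $L^2$ argument for Proposition 3.2 is in the spirit of Dolgopyat [Do].

The constant $\delta$ is not explicit and may be small. We make no claim about larger multiples of $T_N$, or about the baker map.

## 2. Kinematical estimates on the torus

We use the framework of [BDB1, §2]. The notation $X\lesssim Y$ means $X\le CY$ with $C$ independent of $N$, of the times and of the base points; $X\asymp Y$ means that both inequalities hold. The letter $c$ denotes small positive constants.

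For $x=(q,p)$ let $\langle x,x'\rangle=qp'-pq'$ and $U(x)=e^{-i(qP-pQ)/\hbar}$, so that $U(x)U(x')=e^{-i\langle x,x'\rangle/2\hbar}U(x+x')$. The periodization $\Pi:{\cal S}(\mathbb R)\to{\cal H}_N(\kappa)$ intertwines the Weyl quantizations on the plane and on the torus. It satisfies
$$\langle\Pi\psi'|\Pi\psi\rangle=\sum_{m\in\mathbb Z^2}c_m\langle U(m)\psi'|\psi\rangle,\qquad|c_m|=1,\quad c_0=1.\tag{2.1}$$
The Weyl and anti-Wick quantizations of $f$ differ by $O(\hbar)$ in norm, so we use only the former.

For $v\in{\cal S}(\mathbb R)$ put $\Lambda v(y)=\hbar^{-1/4}v(y/\sqrt\hbar)$ and $|x,v\rangle=U(x)\Lambda v$. The initial state is $\psi_0=\Pi|x_0,v\rangle$, with $\|v\|=1$. For profiles in a bounded subset of ${\cal S}$ and every $k$,
$$|\langle x',v'|x,v\rangle|\lesssim\big(1+|x-x'|/\sqrt\hbar\big)^{-k},\qquad Op^W(f)|x,v\rangle=f(x)|x,v\rangle+\sqrt\hbar\,|x,r\rangle,\tag{2.2}$$
with $r$ bounded in ${\cal S}$. In particular $\|\Pi|x,v\rangle\|^2=\|v\|^2+O(\hbar^\infty)$. For $\eta(y)=\pi^{-1/4}e^{-y^2/2}$ we have
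$$\langle x',\eta|x,\eta\rangle=\exp\Big(\frac{i\langle x',x\rangle}{2\hbar}-\frac{|x-x'|^2}{4\hbar}\Big).\tag{2.3}$$

Let $W\subset\mathbb R^2$ be a smooth curve, with arc length $ds$ and unit tangent $e$ having bounded derivatives. Let $\theta$ be a primitive on $W$ of the form $\lambda=-\frac12\langle x,dx\rangle$. For a compactly supported amplitude $a$ and a family of profiles $v_x$, define
$$\Psi[a;v]=(4\pi\hbar)^{-1/4}\int_Wa(x)\,e^{i\theta(x)/\hbar}\,|x,v_x\rangle\,ds,\qquad\Psi[a]=\Psi[a;\eta].$$
Up to a constant phase, $U(m)\Psi[a]$ is the state with the translated amplitude on $W+m$.

Let $R_e$ be the metaplectic rotation that takes the direction $(1,0)$ to $e$ and fixes $\eta$. The composition law of the $U(x)$ gives, along $W$,
$$\frac d{ds}\big(e^{i\theta/\hbar}U(x)\Lambda\big)=-\hbar^{-1/2}\,e^{i\theta/\hbar}U(x)\Lambda\,R_e\partial_yR_e^{-1}.\tag{2.4}$$

**Lemma 2.1.** *Suppose that, for each disc $B$ of radius $\sqrt\hbar$, the set ${\rm supp}\,a\cap(B+\mathbb Z^2)$ has length at most $\nu\sqrt\hbar$. If $v_x$ is bounded in ${\cal S}$, then $\|\Pi\Psi[a;v]\|\lesssim\nu^{1/2}\|a\|_2$.*

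*Proof.* By (2.1) and (2.2), the squared norm is bounded by the quadratic form in $|a|$ with kernel $C\hbar^{-1/2}\sum_m(1+|x-x'-m|/\sqrt\hbar)^{-4}$. Covering the plane by discs of radius $\sqrt\hbar$ shows that the integral of this kernel over $x'\in{\rm supp}\,a$ is $O(\nu)$. Apply Schur's test. ∎

**Lemma 2.2.** *Let $v_x$ and its derivative along $W$ be bounded in ${\cal S}$, and put $\hat v(x)=(4\pi)^{-1/4}\int R_{e(x)}^{-1}v_x\,dy$. Then*
$$\Psi[a;v]=\Psi[\hat va]+\sqrt\hbar\,\big(\Psi[\dot a;w]+\Psi[a;\dot w]\big),$$
*where $w_x$ and $\dot w_x$ are bounded in ${\cal S}$.*

*Proof.* The function $R_e^{-1}v_x-\hat v(x)\eta$ has integral zero, so it is the derivative of a Schwartz function. Hence $v_x-\hat v(x)\eta=R_e\partial_yR_e^{-1}w_x$. Insert (2.4) and integrate by parts. ∎

We next compute the overlap of two nearby arcs. Let $\Gamma_1(s)$ be a short arc parametrized by length, and let $\Gamma_2(s)=\Gamma_1(s)+D(s)e^\perp(s)$, where $e^\perp$ is the unit normal with $\langle e,e^\perp\rangle=1$. Assume that $D$ has bounded derivatives of all orders, and that $|D|\asymp d$ and $|\dot D|\lesssim d$ for some small $d\ge0$.

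**Lemma 2.3.** *Let $a_j$ be compactly supported on $\Gamma_j$, with bounded derivatives of all orders, and let $0<\epsilon<\frac1{10}$.*

*(i) If $d\ge\hbar^{1-\epsilon}$, then $\langle\Psi[a_2]|\Psi[a_1]\rangle=O(\hbar^\infty)$.*

*(ii) Let $d\le\hbar^{3/4}$, and let each $x\in\Gamma_1$ be joined to a point $hx\in\Gamma_2$ by a path of length $O(d)$. Then*
$$\langle\Psi[a_2]|\Psi[a_1]\rangle=\int_{\Gamma_1}a_1(x)\overline{a_2(hx)}\,e^{i\Delta(x)/\hbar}\,ds+O(\hbar^{1/5}),$$
*where*
$$\Delta(x)=\theta_1(x)-\theta_2(hx)+\int_x^{hx}\lambda.\tag{2.5}$$

*Proof.* Put $z=\Gamma_1(s)-\Gamma_2(s+r)$. By (2.3), the overlap is
$$(4\pi\hbar)^{-1/2}\iint a_1(s)\overline{a_2(s+r)}\,|\dot\Gamma_2(s+r)|\,e^{iF(s,r)/\hbar}\,ds\,dr,$$
where
$$F=\theta_1(s)-\theta_2(s+r)+\tfrac12\langle\Gamma_2(s+r),\Gamma_1(s)\rangle+\tfrac i4|z|^2.$$
Up to $O(\hbar^\infty)$ we may restrict to $|r|\le\hbar^{1/2-\epsilon/4}$. We have $z=-re-De^\perp+O((|r|+d)^2)$ and $\dot\Gamma_2(s+r)=e(s)+O(|r|+d)$. Therefore
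$$\partial_sF=-\tfrac12\langle z,\dot\Gamma_1+\dot\Gamma_2\rangle+\tfrac i2z\cdot(\dot\Gamma_1-\dot\Gamma_2)=-D+O((|r|+d)^2),$$
$$\partial_rF=-\tfrac12\langle z,\dot\Gamma_2\rangle-\tfrac i2z\cdot\dot\Gamma_2=\tfrac i2r+O(d+r^2).$$

(i) Here $r^2\ll d$, so $|\partial_sF|\asymp d$. All $s$-derivatives of $\partial_sF$ are bounded, so by interpolation they are $O(d^{1-\epsilon/2})$. Since ${\rm Im}\,F\ge0$, each integration by parts in $s$ gains a factor $\hbar d^{-1-\epsilon/2}\le\hbar^{\epsilon/2}$.

(ii) We have $F(s,r)={\rm Re}\,F(s,0)+\frac i4r^2+O(d^2+d|r|+|r|^3)$, and the remainder is $O(\hbar^{6/5})$. Moreover ${\rm Re}\,F(s,0)$ is (2.5) for the normal segment from $\Gamma_1(s)$ to $\Gamma_2(s)$. By Stokes' formula it differs from $\Delta$ by $O(d^2)$. Freezing $a_2$ and integrating the Gaussian in $r$ gives the result. ∎

## 3. The classical Anosov maps

### 3.1 Presentation of the model and of the results

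We also write $\Phi$ for a lift to the plane, so that $\Phi(x+m)=\Phi(x)+Am$. We assume ${\rm Tr}\,A>2$; the other case is dealt with at the end of Section 4. There is then a unit unstable vector field $e$ with $D\Phi\,e=J\,e\circ\Phi$, where $J=J_1$. For $n\in\mathbb Z$ we have $J_n=|D\Phi^ne|$.

A *box* is a product neighbourhood of small fixed size $\rho_0$, and a *plaque* is an unstable arc crossing a box. The letter $h$ denotes the stable holonomy between plaques. We use the following known facts, in which $\alpha\in(0,1)$ is fixed small enough.

**(A1) Regularity** [KH, HK]. The stable and unstable line fields, the product charts and the local holonomies are uniformly $C^{1+\alpha}$. The leaves are smooth, with uniformly bounded derivatives. In particular, two plaques of a box satisfy the geometric assumptions of Lemma 2.3. No leaf is closed on the torus, and a leaf in the plane crosses a box at most once.

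**(A2) Distortion** [KH, Bw]. For $n\ge0$ we have $e^{cn}\lesssim J_n\lesssim e^{Cn}$. Along unstable leaves, all derivatives of $\Phi^{-n}$ are $O(e^{-cn})$, so those of $\ln J_n\circ\Phi^{-n}$ are bounded. For $g\in C^1(\mathbb T^2)$, the sums $\sum_{j=0}^{n-1}(g\circ\Phi^j-g\circ\Phi^j\circ h)$ are bounded in $C^\alpha$ on a plaque, uniformly in $n$. Since area is preserved, $\Phi^n$ ($n\in\mathbb Z$) maps a short stable arc of length $d$ at $x$ to one of length $\asymp d/J_n(x)$, as long as this number stays bounded.

**(A3) Affine parameters** [KL]. The unstable leaves have smooth parametrizations $u_x$ with
$$u_x(0)=x,\qquad u_x'(0)=e(x),\qquad\Phi(u_x(y))=u_{\Phi x}(J(x)y).$$
They depend continuously on $x$ in the $C^\infty$ topology. Changing the base point within a leaf changes the parameter by an affine map.

**(A4) Mixing and large deviations.** For an unstable arc $W$ of bounded length and any $\sigma>0$,
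$$\Big|\int_Wb\,f\circ\Phi^n\,ds-\int_Wb\,ds\int_{\mathbb T^2}f\,dx\Big|\lesssim e^{-cn}\|b\|_{C^1}\|f\|_{C^1},$$
$$\big|\{x\in W:|\ln J_n(x)-\gamma n|>\sigma n\}\big|\lesssim e^{-c(\sigma)n}.$$
These follow from the corresponding statements for the area [Bw, Yo] by thickening $W$ along stable leaves.

**(A5) Rigidity.** If the stable line field is smooth along unstable leaves, with uniform bounds, then it is $C^\infty$ by Journé's lemma [Jo]. If it is $C^\infty$, then $\Phi$ is $C^\infty$-conjugate to $A$, by the theorems of Hurder–Katok [HK] and Avez [Av].

Nonlinearity enters only through the next two propositions.

**Proposition 3.1.** *Let $\Phi$ be nonlinear. There is $\beta>0$ with the following property. Let $H$ be the stable holonomy between two plaques of a box at distance $d>0$, written in affine parameters. Then, for all $c_0\in\mathbb R$ and $\rho>0$,*
$$\big|\{y:|\ln H'(y)-c_0|\le\rho\}\big|\lesssim(\rho/d)^\beta.$$

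**Proposition 3.2.** *Let $\Phi$ be nonlinear. There are $\delta_0,C_0>0$, depending only on $\Phi$, with the following property. Let $W$ be an unstable arc of length at most $1$, and let $B\ge1$ and $\xi\ge2$. Let $\varphi$ be a real function on $W$, $b$ a complex one, and $\sigma\in\mathbb R$, with*
$$|\dot\varphi|\ge B^{-1},\qquad\|\dot\varphi\|_{C^\alpha}\le B,\qquad\|b\|_{C^\alpha}\le B,\qquad|\sigma|\le B.$$
*Then, for all integers $n,n'\ge(1-\delta_0)\ln\xi/\gamma$,*
$$\Big|\int_We^{i\xi\varphi}\,b\,J_n^{\,i\sigma}\,f\circ\Phi^{n'}\,ds\Big|\lesssim\|f\|_{C^1}B^{C_0}\xi^{-\delta_0}.$$

### 3.2 Proof of Proposition 3.1

Write the stable direction as $e^\perp+\Sigma e$, where $\Sigma\in C^{1+\alpha}(\mathbb T^2)$. In the frame $(e,e^\perp)$,
$$D\Phi=\begin{pmatrix}J&J^*\\0&J^{-1}\end{pmatrix},\tag{3.1}$$
with entries that are smooth along unstable leaves. Invariance of the stable direction reads $\Sigma=J^{-2}\,\Sigma\circ\Phi-J^*/J$.

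Put $\Sigma_x(y)=\Sigma(u_x(y))/|u_x'(y)|^2$. Differentiating (A3) gives $J(u_x(y))|u_x'(y)|=J(x)|u_{\Phi x}'(J(x)y)|$. Hence $\Sigma_x(y)-J(x)^{-2}\Sigma_{\Phi x}(J(x)y)$ is smooth in $y$, and
$$\Sigma_x'(y)=J(x)^{-1}\Sigma'_{\Phi x}(J(x)y)+G_x(y),\tag{3.2}$$
where $G_x$ is smooth and depends continuously on $x$ in the $C^\infty$ topology.

**Lemma 3.3.** *There are functions $Z_x(y)$, jointly continuous on $\mathbb T^2\times\mathbb R$, with the following properties.*

*(i) $Z_x-\Sigma_x'$ is smooth on $[-1,1]$, with bounds uniform in $x$.*

*(ii) For $n\ge0$, the function $Z_x(y)-J_n(x)^{-1}Z_{\Phi^nx}(J_n(x)y)$ is affine in $y$.*

*(iii) Let $\Phi$ be nonlinear and $k_0\in\mathbb N$. There is $c>0$ such that, for every $x$ and every polynomial $P$ of degree at most $k_0$, one has $|Z_x+P|\ge c$ on some subinterval of $[-1,1]$ of length $c$.*

*Proof.* Let $\tilde G_x(y)=G_x(y)-G_x(0)-yG_x'(0)$ and $\mu_j=J_j(\Phi^{-j}x)$. Define
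$$Z_x(y)=\Sigma_x'(y)+\sum_{j\ge1}\mu_j\,\tilde G_{\Phi^{-j}x}(y/\mu_j).$$
On compact sets, the $j$-th term and each of its derivatives is $O(\mu_j^{-1})$. This gives continuity and (i). Shifting the index and using (3.2), we get
$$J(x)^{-1}Z_{\Phi x}(J(x)y)=Z_x(y)-G_x(0)-yG_x'(0),$$
which gives (ii).

For (iii), suppose first that some $Z_x$ is a polynomial on $[-1,1]$. Then $\Sigma$ is smooth along an open unstable arc. This arc contains a point $x'$ with dense forward orbit, because such points are dense and form a union of stable leaves. The function $Z_{x'}$ is smooth near $0$. By (ii) and Taylor's formula, $Z_{\Phi^nx'}$ is therefore within $O(1/J_n(x'))$ of an affine function on $[-1,1]$.

By density and continuity, every $Z_x$ is then affine on $[-1,1]$. By (i), the stable direction is uniformly smooth along unstable leaves. In view of (A5), this contradicts nonlinearity.

So no $Z_x$ is a polynomial on $[-1,1]$, and compactness gives $M:=\sup_{[-1,1]}|Z_x+P|\gtrsim1$. The $Z_x$ are bounded in $C^\alpha$ and $P$ lies in a finite-dimensional space, so $\|Z_x+P\|_{C^\alpha}\lesssim M$. Hence $|Z_x+P|\ge M/2$ on an interval of length $\gtrsim1$. ∎

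**Lemma 3.4.** *Let $\Phi$ be nonlinear. There are $c,r_*>0$ with the following property. Let $x,x'$ be joined by a stable arc of length $0<d\lesssim\rho_0$, and let $H=u_{x'}^{-1}\circ h\circ u_x$. For every $c_0\in\mathbb R$ and $0<r\le r_*$, the interval $[-r,r]$ contains an interval of length $cr$ on which $|\ln H'-c_0|\ge crd$.*

*Proof.* Replace $x,x'$ by their images under $\Phi^n$, with $n\in\mathbb Z$. By (A3), this rescales the variable of $\ln H'$ by $J_n(x)$ and adds a constant to it. The pair $(r,d)$ becomes $(J_nr,d_n)$ with $d_n\asymp d/J_n$, so the statement is unchanged up to constants. Since $rd$ is small, we can choose $n$ so that the new values are both small and satisfy
$$r\asymp d^{\alpha/2}.$$
We assume this from now on.

Use the smooth chart $(y,z)\mapsto u_x(y)+z\,e^\perp(u_x(y))/|u_x'(y)|$. In it, the stable leaves solve $dy/dz=\tilde\Sigma(y,z)$, where $\tilde\Sigma\in C^{1+\alpha}$ and $\tilde\Sigma(y,0)=\Sigma_x(y)$.

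The unstable leaf through $x'$ is a graph $z=D(y)$ with uniformly bounded derivatives, and $d_1=D(0)$ satisfies $|d_1|\asymp d$. The slope of the unstable field is $C^{1+\alpha}$ and vanishes on $z=0$, so $D'/D$ is bounded in $C^\alpha$. Thus, for $|y|\le2r$,
$$D(y)=d_1+O(dr),\qquad D'(y)=O(d),\qquad D'(y)=D'(0)+O(dr^\alpha).\tag{3.3}$$

Let $Y(y,z)$ be the solution of the stable equation with $Y(y,0)=y$. Let $\hat h(y)=y+O(d)$ be the abscissa of the holonomy image of $(y,0)$, so that $\hat h=Y(y,D(\hat h))$. The variational equation gives
$$\ln\partial_yY(y,z)=z\Sigma_x'(y)+O(|z|^{1+\alpha}).$$
Differentiating the equation for $\hat h$, we obtain
$$\ln\hat h'(y)=D(\hat h(y))\,\Sigma_x'(y)+\Sigma_x(y)\,D'(\hat h(y))+O(d^{1+\alpha}).\tag{3.4}$$
The remainder is $O(dr^2)$. By (3.3) and (3.4), $\hat h'(y)=\hat h'(0)+O(dr^\alpha)$. So $\hat h$ is affine on $[-r,r]$ up to $O(dr^{1+\alpha})$.

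Call a function on $[-r,r]$ *regular* if it is within $O(dr^{1+\alpha})$ of a function whose derivatives of all orders are uniformly bounded. We have just shown that $\phi\circ\hat h$ is regular whenever $\phi$ has uniformly bounded derivatives. By (3.3), the following two functions are therefore regular:
$$(D\circ\hat h-d_1)\Sigma_x'=(D\circ\hat h-d_1)\Sigma_x'(0)+O(dr^{1+\alpha}),$$
$$\Sigma_x\cdot D'\circ\hat h=(\Sigma_x(0)+y\Sigma_x'(0))\,D'\circ\hat h+O(dr^{1+\alpha}).$$
Finally, $H=\Xi\circ\hat h$, where $\Xi$ converts the abscissa into the affine parameter on the leaf through $x'$. The map $\Xi$ is uniformly smooth with $\Xi'\asymp1$, so $\ln\Xi'\circ\hat h$ is regular too.

By (3.4) and Lemma 3.3(i), $\ln H'-d_1Z_x$ is regular. Fix an integer $k_0\ge1+2/\alpha$, so that $r^{k_0+1}\lesssim dr^{1+\alpha}$. Taylor's formula gives, on $[-r,r]$,
$$\ln H'=d_1Z_x+(\text{a polynomial of degree}\le k_0)+O(dr^{1+\alpha}).$$
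Choose $n\ge0$ such that $r_1=1/J_n(x)$ satisfies $r_1\le r$ and $r_1\asymp r$. By Lemma 3.3(ii), for $|y|\le1$,
$$\frac{\ln H'(r_1y)-c_0}{d_1r_1}=Z_{\Phi^nx}(y)+P(y)+O(r^\alpha),\qquad\deg P\le k_0.$$
Lemma 3.3(iii) concludes the proof. ∎

*Proof of Proposition 3.1.* Let $E$ be the set to be estimated. By (A3), Lemma 3.4 applies around every point of the plaque. So there is a fixed integer $M$ with the following property: if an interval of length between $C\rho/d$ and $r_*$ is divided into $M$ equal parts, one of them misses $E$. Repeating the division $j$ times, with $M^{-j}\asymp\rho/d$, gives $|E|\lesssim(1-1/M)^j$. This is the claim, with $\beta=-\ln(1-1/M)/\ln M$. ∎

### 3.3 Proof of Proposition 3.2

Let $\|f\|_{C^1}\le1$ and put
$$\mu=\alpha/10,\qquad k=\lfloor(1-2\mu)\ln\xi/\gamma\rfloor.$$
We shall take $\delta_0\le\mu$, so that $n-k$ and $n'-k$ are at least $\mu\ln\xi/\gamma$. We may assume $B\le\xi^{\mu/2}$, since otherwise the estimate is trivial for large $C_0$. In this proof, the exponents $c$ depend only on $\Phi$.

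Using a partition of unity on the torus, we restrict to the points whose image under $\Phi^k$ lies in a given box. Let $W_j$ be the components of $\Phi^kW$ in that box, and let $p_j$ be the length of $\Phi^{-k}W_j$. Discard the at most two components that do not cross the box, and those with $p_j\notin[\xi^{-1+\mu},\xi^{-1+3\mu}]$. By (A2) and (A4), their total weight $\sum p_j$ is $O(\xi^{-c})$.

Fix a plaque $I$ of the box. For $w\in I$, let $h_jw\in W_j$ be its holonomy image and $Y_j(w)$ the affine parameter of that image. Since $\Phi^{-k}$ is affine in these parameters,
$$\xi\varphi(\Phi^{-k}h_jw)={\rm const}+\omega_jY_j(w)+O(B\xi p_j^{1+\alpha}),\qquad|\omega_j|\gtrsim\xi p_j/B\ge\xi^{\mu/2}.$$
The remainder is $O(B\xi^{-c})$, because $3\mu(1+\alpha)<\alpha$.

Next, $f(\Phi^{n'-k}h_jw)=f(\Phi^{n'-k}w)+O(\xi^{-c})$. By (A2), $J_n(\Phi^{-k}h_jw)^{i\sigma}$ is the product of $J_{n-k}(w)^{i\sigma}$ and a function of $C^\alpha$ norm $O(B)$. Hence, up to $O(B^2\xi^{-c})$, the integral equals
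$$\int_IF(w)\sum_jp_j\,b_j(w)\,e^{i\omega_jY_j(w)}\,dw,\qquad|F|\le1,\quad\|b_j\|_{C^\alpha}\lesssim B^2,$$
where $F=J_{n-k}^{\,i\sigma}\,f\circ\Phi^{n'-k}$ does not depend on $j$. By the Cauchy–Schwarz inequality, its squared modulus is at most
$$C\sum_{j,l}p_jp_l|I_{jl}|,\qquad I_{jl}=\int_Ib_j\bar b_l\,e^{i(\omega_jY_j-\omega_lY_l)}\,dw.\tag{3.5}$$

In the variable $y=Y_j$, the phase of $I_{jl}$ is $\omega_jy-\omega_lH(y)$, where $H$ is the holonomy from $W_j$ to $W_l$. Put
$$\Omega=\max(|\omega_j|,|\omega_l|),\qquad\rho=\Omega^{-\alpha/8},\qquad\ell=\Omega^{-1+\alpha/4}.$$
The derivative of the phase has modulus $\gtrsim\rho\Omega$ outside the set
$$E=\{y:|\ln H'(y)-\ln|\omega_j/\omega_l||\le\rho\}.$$

Divide the domain into intervals of length $\asymp\ell$. On an interval not contained in $E$, freeze the amplitude and linearize the phase at a point outside $E$. The mean value of the integrand on that interval is then bounded by
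$$CB^4\big(\ell^\alpha+\Omega\ell^{1+\alpha}+(\rho\Omega\ell)^{-1}\big)\lesssim B^4\Omega^{-\alpha/8}.$$
By Proposition 3.1, the remaining intervals have total length $O((\rho/d_{jl})^\beta)$, where $d_{jl}$ is the distance between $W_j$ and $W_l$. Since $\rho\lesssim\xi^{-\mu\alpha/16}$, we obtain
$$|I_{jl}|\lesssim B^4\xi^{-c}\qquad\text{whenever }d_{jl}\ge d_*:=\xi^{-\mu\alpha/32}.$$

It remains to bound the weight of the other pairs. Fix $j$ and $d\ge d_*$, and apply (A4) to a bump function of width $O(d)$ around $W_j$. This gives
$$\sum_{l:\,d_{jl}<d_*}p_l\lesssim d+e^{-ck}/d.$$
The choice $d=\max(d_*,e^{-ck/2})$ makes this a negative power of $\xi$. So (3.5) is $O(B^4\xi^{-c})$, and the proposition follows. ∎

## 4. The quantized Anosov maps

### 4.1 Propagation along unstable leaves

After conjugation by a translation, which removes the flux, we have $\Phi=\phi_1\circ A$. Here $\phi_s$ is the flow of a smooth periodic Hamiltonian $g_s$, possibly time-dependent. Let $V$ be the product of the time-one propagator of $Op^W(g_s)$ and the metaplectic operator $M(A)$. For those $\kappa$ for which $M(A)$ preserves ${\cal H}_N(\kappa)$, it induces a unitary operator $V_\kappa$ with $V_\kappa\Pi=\Pi V$ [BDB1, BoDB].

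Besides unitarity, we use only the fixed-time propagation of coherent states [CR]:
$$V|x,v\rangle=e^{iS(x)/\hbar}\,|\Phi x,\,M_xv+\sqrt\hbar\,r\rangle,\qquad dS=\Phi^*\lambda-\lambda.\tag{4.1}$$
Here $M_x$ is a metaplectic operator above $D\Phi(x)$, smooth and periodic in $x$. The remainder $r$ is bounded in ${\cal S}$, uniformly in $x$, in $\hbar$, and in $v$ in a bounded set.

If $\theta$ is a primitive of $\lambda$ on a leaf $W$, we use on $\Phi W$ the primitive $(\theta+S)\circ\Phi^{-1}$.

**Lemma 4.1.** *There is a unimodular function $\varrho$ on $\mathbb T^2$, depending smoothly on $(x,e(x))$, with the following property. For an amplitude $a$ on an unstable leaf, put*
$$({\cal L}a)(\Phi x)=J(x)^{-1/2}\varrho(x)\,a(x).$$
*Then $V\Psi[a]-\Psi[{\cal L}a]$ is a sum of three terms $\sqrt\hbar\,\Psi[b;w]$. In each of them $w$ is bounded in ${\cal S}$, ${\rm supp}\,b\subset\Phi({\rm supp}\,a)$, and $\|b\|_2\lesssim\|a\|_2+\|\dot a\|_2$.*

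*Proof.* By (4.1),
$$V\Psi[a]=\Psi\big[(a/J)\circ\Phi^{-1};\,M_x\eta+\sqrt\hbar\,r\big].$$
The operator $R_{e(\Phi x)}^{-1}M_xR_{e(x)}$ lies above the matrix (3.1). Up to a phase, it is the product of the unitary dilation by $J(x)$ and a Fourier multiplier equal to $1$ at the origin. It therefore multiplies the integral of a function by $J(x)^{1/2}\varrho(x)$, with $|\varrho|=1$. Apply Lemma 2.2 to the profiles $M_x\eta$. ∎

Now fix an unstable arc $W_0$ of bounded length, and put $W_n=\Phi^nW_0$ for $0\le n\le2T_N$. We enlarge $W_0$ at both ends, so that every plaque meeting the support of one of our amplitudes lies in $W_n$. We regard $J_n$ as a function on $W_n$ through $\Phi^{-n}$.

Call an amplitude on $W_n$ *tame* if it and all its derivatives are $O(J_n^{-1/2})$. Since $\int_{W_n}J_n^{-1}ds=|W_0|$, a tame amplitude satisfies $\|a\|_2+\|\dot a\|_2\lesssim1$.

**Lemma 4.2.** *(i) Let $x,x'\in W_0$ and $m\in\mathbb Z^2\setminus\{0\}$. If $\Phi^nx$ and $\Phi^n(x'+m)$ are joined by a short stable arc of length $d$, then $d\gtrsim1/J_n(x)$.*

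*(ii) If an amplitude on $W_n$ is supported where $J_n\le J_{\max}$, then Lemma 2.1 applies with $\nu\lesssim1+\sqrt\hbar\,J_{\max}$.*

*(iii) For tame $a$ and $b$,*
$$\langle\Psi[b]|\Psi[a]\rangle=\int a\bar b\,ds+O(\hbar^{1/5}).$$
*If $a$ is supported where $J_n\lesssim N^{1-\epsilon}$, the same formula holds for $\langle\Pi\Psi[b]|\Pi\Psi[a]\rangle$.*

*Proof.* (i) No leaf is closed on the torus, so $W_0$ and $W_0+m$ are disjoint. By compactness their distance is $\gtrsim1$, uniformly over arcs of bounded length. If $dJ_n(x)$ were small, (A2) would join $x$ to $x'+m$ by an arc of length $\lesssim dJ_n(x)$, which is impossible.

(ii) By (i), the plaques of $W_n$ that meet the support in a given box of the torus are $c/J_{\max}$-separated. So $O(1+\sqrt\hbar J_{\max})$ of them meet a disc of radius $\sqrt\hbar$.

(iii) Cut $W_n$ into pieces of small fixed length by a smooth partition of unity. Their number is polynomial in $N$. On each piece $J_n$ is constant up to a bounded factor, and $\sum_{\rm pieces}J_n^{-1}\lesssim1$.

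A translate $W_n+A^nm$ crosses the box around a given piece at most once. Its part outside that box contributes $O(\hbar^\infty)$ by (2.3), summably in $m$. For $m=0$, apply Lemma 2.3(ii) with $d=0$ and sum over the pieces. For $m\ne0$, the support condition and (i) give $d\gtrsim N^{-1+\epsilon}$, so Lemma 2.3(i) applies. Conclude by (2.1). ∎

### 4.2 The interference terms

**Proposition 4.3.** *Let $a\in C_c^\infty(W_0)$ have bounded derivatives of all orders, and put $\psi_n=V_\kappa^n\Pi\Psi[a]$. For every $\epsilon>0$ there is $c>0$ such that, for $0\le n\le(1-2\epsilon)T_N$,*
$$\langle\psi_n|Op_\kappa^W(f)\psi_n\rangle=\int_{W_0}|a|^2\,f\circ\Phi^n\,ds+O(N^{-c}).\tag{4.2}$$
*If $\Phi$ is nonlinear, there is $\epsilon>0$, depending only on $\Phi$, such that (4.2) holds for $0\le n\le(1+\epsilon)T_N$.*

*Proof.* We may take $\epsilon$ small. Constants $C,C_1,C_2$ appearing in exponents depend only on $\Phi$.

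*Step 1: removal of atypical expansion rates.* Let $n_1=\lfloor(1-2\epsilon)T_N\rfloor$. Choose $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. On $W_0$ define
$$\zeta_n=\zeta\Big(\frac{\ln J_n-\gamma n}{\epsilon\ln N}\Big)\quad(n\le n_1),\qquad\zeta_n=\zeta_{n_1}\quad(n>n_1).$$
Put $a_n={\cal L}^n(\zeta_na)$. By (A2) these amplitudes are tame. On their supports,
$$J_n\le N^{1-\epsilon}\quad(n\le n_1),\qquad N^{1-3\epsilon}\lesssim J_n\lesssim N^{1+C_1\epsilon}\quad(n_1\le n\le(1+\epsilon)T_N).\tag{4.3}$$

Lemmas 4.1, 4.2(ii) and 2.1 give
$$\|V_\kappa\Pi\Psi[a_n]-\Pi\Psi[{\cal L}a_n]\|\lesssim\hbar^{1/2}N^{1/4+C_1\epsilon/2}\lesssim N^{-1/5}.$$

The difference ${\cal L}a_n-a_{n+1}$ is tame, and it vanishes for $n\ge n_1$. For $n<n_1$ it is supported where
$$J_{n+1}\lesssim N^{1-\epsilon}\qquad\text{and}\qquad|\ln J_{n+1}-\gamma(n+1)|\ge\tfrac13\epsilon\ln N.$$
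The second condition can hold only if $n\gtrsim\epsilon\ln N$. By (A4), it then defines a subset of $W_0$ of length $O(N^{-c})$. So Lemma 4.2(iii) gives $\|\Pi\Psi[{\cal L}a_n-a_{n+1}]\|=O(N^{-c})$.

Summing these errors over $O(\ln N)$ steps and using unitarity, we get $\psi_n=\Pi\Psi[a_n]+O(N^{-c})$. By (2.2) and Lemma 2.1, $Op^W_\kappa(f)\Pi\Psi[a_n]=\Pi\Psi[fa_n]+O(N^{-1/5})$. Hence
$$\langle\psi_n|Op^W_\kappa(f)\psi_n\rangle=\sum_{m\in\mathbb Z^2}c_{A^nm}\langle U(A^nm)\Psi[a_n]|\Psi[fa_n]\rangle+O(N^{-c}).\tag{4.4}$$

By Lemma 4.2(iii) and (A4), the term $m=0$ is the right-hand side of (4.2). For $n\le n_1$ the other terms are negligible, by the same lemma. This proves the first assertion. From now on, $\Phi$ is nonlinear and $n_1\le n\le(1+\epsilon)T_N$.

*Step 2: the interfering pairs.* Take $n_0=\lceil C_2\epsilon\ln N\rceil$, with $C_2$ so large that
$$N^{(C_1+2)\epsilon}\lesssim J_{n_0}\lesssim N^{C\epsilon}.$$
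Put $k=n-n_0$ and $k_1=n_1-n_0$. Cut $W_{n_0}$ into $O(N^{C\epsilon})$ pieces $I_i$ of small fixed length, using a smooth partition of unity $\chi_i$. We must bound the sum over $i$ and $m\ne0$ of the moduli of
$$E_{i,m}=\big\langle U(A^nm)\Psi[a_n]\,\big|\,\Psi[(\chi_i\circ\Phi^{-k})fa_n]\big\rangle.$$
Call $(i,m)$ *close* if $W_{n_0}+A^{n_0}m$ meets the box around $I_i$. There are $O(N^{C\epsilon})$ close pairs.

Suppose that a point of $\Phi^kI_i\cap{\rm supp}\,a_n$ is within $\hbar^{1-\epsilon}$ of $W_n+A^nm$. Going back $k$ steps, (A2) and (4.3) give a stable arc from $I_i$ to $W_{n_0}+A^{n_0}m$ of length
$$\lesssim\hbar^{1-\epsilon}J_n/J_{n_0}\lesssim N^{-\epsilon}.$$
So $(i,m)$ is close. Cutting into pieces as in Lemma 4.2(iii) and using Lemma 2.3(i), we see that the pairs which are not close contribute $O(\hbar^\infty)$ in total.

*Step 3: reduction to a classical integral.* Fix a close pair. Let $h$ be the stable holonomy from $I_i$ to the translated leaf, and let $d_0$ be the distance between them. By Lemma 4.2(i), $N^{-C\epsilon}\lesssim d_0\lesssim1$.

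By (4.3), at time $n$ every piece of $\Phi^kI_i$ meeting ${\rm supp}\,a_n$ is at distance $\lesssim N^{-1+C\epsilon}\le\hbar^{3/4}$ from the translated leaf. We apply Lemma 2.3(ii) to each piece, taking the stable arcs as paths. On the piece containing $\Phi^kx$, both amplitudes and their derivatives are $O(J_k(x)^{-1/2})$. The errors therefore add up to $O(\hbar^{1/5})$.

The phase (2.5) is invariant under the dynamics. Indeed, under one step each primitive $\theta$ increases by $S$, and $\int_x^{hx}\lambda$ increases by $S(hx)-S(x)$. These changes cancel. So, up to an additive constant, the phase at $\Phi^kx$ equals the phase $\Delta(x)$ at time $n_0$.

Changing variables from $\Phi^kI_i$ to $I_i$, we find
$$|E_{i,m}|=\Big|\int_{I_i}e^{i\Delta/\hbar}\,b\,\tilde\zeta\,\tilde\zeta'\,f\circ\Phi^k\,ds\Big|+O(\hbar^{1/5}).\tag{4.5}$$
Here, with $x'=hx-A^{n_0}m\in W_{n_0}$,
$$b(x)=\chi_i(x)\,({\cal L}^{n_0}a)(x)\,\overline{({\cal L}^{n_0}a)(x')}\;\prod_{j=0}^{k-1}\frac{(J^{1/2}\varrho)(\Phi^jx)}{(J^{1/2}\varrho)(\Phi^jhx)},$$
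and $\tilde\zeta(x)=\zeta_{n_1}(\Phi^{-n_0}x)$, $\tilde\zeta'(x)=\zeta_{n_1}(\Phi^{-n_0}x')$. By (A2), $b$ is bounded in $C^\alpha$.

*Step 4: cancellation.* By Stokes' formula, $\Delta(x_2)-\Delta(x_1)$ is, up to sign, the area between the two leaves and the stable arcs through $x_1$ and $x_2$. In a $C^{1+\alpha}$ product chart, the area form has a positive $C^\alpha$ density. Hence
$$\|\dot\Delta\|_{C^\alpha}\lesssim1,\qquad|\dot\Delta|\asymp d_0\gtrsim N^{-C\epsilon}.$$

By (A2), each of $\tilde\zeta$ and $\tilde\zeta'$ has the form
$$\zeta\Big(\frac{\ln J_{k_1}(x)+g(x)}{\epsilon\ln N}\Big),$$
where $g$ is real and has bounded $C^\alpha$ seminorm on $I_i$. Write both factors by Fourier inversion of $\zeta$, with dual variables $\sigma$ and $\sigma'$. The integral in (4.5) becomes a superposition, with a Schwartz weight in $(\sigma,\sigma')$, of integrals of the form treated in Proposition 3.2. Their parameters are
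$$\xi=1/\hbar,\qquad\varphi=\Delta,\qquad B\lesssim N^{C\epsilon}(1+|\sigma|+|\sigma'|),$$
and the two times are $k_1$ and $k$. Both times are at least $(1-C\epsilon)T_N$, so the proposition applies when $\epsilon$ is small. It yields
$$|E_{i,m}|\lesssim N^{C\epsilon-\delta_0}+N^{-1/5}.$$

Summing over the close pairs, the terms $m\ne0$ in (4.4) contribute $O(N^{C\epsilon-\delta_0}+N^{C\epsilon-1/5})$. Neither $C$ nor $\delta_0$ depends on $\epsilon$. For $\epsilon$ small enough in terms of $\Phi$, this is $O(N^{-c})$. ∎

### 4.3 The proof of Theorem 1.1

Let $P_x$ be the unimodular matrix with columns $e(x)$ and $e^\perp(x)+\Sigma(x)e(x)$. Its metaplectic operator $M(P_x)$ is the product of $R_{e(x)}$ and a Fourier multiplier equal to $1$ at the origin. Put
$$w=M(P_{x_0})^{-1}v,\qquad x_t=\Phi^tx_0,\qquad\ell_t=\sqrt\hbar\,J_t(x_0).$$
We shall show that, uniformly from $t=0$ up to the final time in (ii) or (iii),
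$$O_f[t,N](x_0)=\int_{\mathbb R}f\big(u_{x_t}(\ell_ty)\big)\,|w(y)|^2\,dy+o(1).\tag{4.6}$$

The functions $w$ form a bounded set in ${\cal S}$. Cutting them off at large $|y|$ changes both sides of (4.6) by an arbitrarily small amount as $N\to\infty$, uniformly in $t$. We may therefore assume that they are supported in a fixed interval.

Define an amplitude on the leaf through $x_0$ by $a^0(u_{x_0}(\sqrt\hbar y))=\hbar^{-1/4}w(y)$, and put $a^t={\cal L}^ta^0$.

*The first $K$ steps.* Fix a large integer $K$. Let $\mu=J_K(x_0)$ and $w_\mu(y)=\mu^{-1/2}w(y/\mu)$. Since $D\Phi^K(x_0)=P_{x_K}\,{\rm diag}(\mu,\mu^{-1})\,P_{x_0}^{-1}$, iterating (4.1) gives, up to a phase,
$$V^K|x_0,v\rangle=|x_K,\,M(P_{x_K})w_\mu+O_K(\sqrt\hbar)\rangle.$$
The amplitude $a^K$ is supported on an arc of length $O_K(\sqrt\hbar)$. Along this arc, the operator $R_e\partial_yR_e^{-1}$ in (2.4) is constant up to $O_K(\sqrt\hbar)$. Integrating (2.4) gives, up to a phase,
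$$\Psi[a^K]=|x_K,\,R_{e(x_K)}\big((4\pi)^{-1/4}\eta*w_\mu\big)+O_K(\sqrt\hbar)\rangle.$$
Both remainders are measured in ${\cal S}$.

The two main profiles are obtained from $w_\mu$ by Fourier multipliers equal to $1$ at the origin, followed by $R_{e(x_K)}$. As $\|w_\mu'\|\lesssim1/\mu$, they differ by $O(1/\mu)$ in $L^2$. So, up to a phase,
$$V_\kappa^K\psi_0=\Pi\Psi[a^K]+O(e^{-cK})+o(1).$$

*The times $K\le t\le\tau$.* The amplitude $a^t$ is supported on an arc of length $\lesssim\ell_t\lesssim1$, and it satisfies $\|a^t\|_2\lesssim1$ and $\|\dot a^t\|_2\lesssim1/\ell_t$. By Lemma 4.1 and Lemma 2.1 with $\nu\lesssim1$, the error made at step $t$ is
$$O(\sqrt\hbar/\ell_t)=O(1/J_t(x_0))=O(e^{-ct}).$$
Summing, we obtain, up to a phase,
$$V_\kappa^t\psi_0=\Pi\Psi[a^t]+O(e^{-cK})+o(1),\qquad K\le t\le\tau.\tag{4.7}$$

*Proof of (4.6).* For $t\le K$ it follows from (4.1) and (2.2).

For $K\le t\le\tau-K$ we have $\ell_t\lesssim e^{-cK}$. By (2.2) and Lemma 2.1,
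$$\|(Op_\kappa^W(f)-f(x_t))\,\Pi\Psi[a^t]\|\lesssim\ell_t+\sqrt\hbar.$$
Hence both sides of (4.6) equal $f(x_t)\|w\|^2+O(e^{-cK})+o(1)$.

For $t\ge\tau-K$, start from (4.7) at time $\tau-K$. The amplitude $a^{\tau-K}$ satisfies the assumptions of Proposition 4.3, with bounds depending on $K$ but not on $x_0$ or $N$. That proposition gives
$$O_f[t,N](x_0)=\int|a^0|^2\,f\circ\Phi^t\,ds+O(e^{-cK})+o(1).$$
This holds up to the final time in (ii). If $\Phi$ is nonlinear, it holds up to $\tau+(1+\delta)T_N$, where $\delta$ is half the constant $\epsilon$ of the second assertion of Proposition 4.3. By (A3), the integral here is the one in (4.6), up to $O(\sqrt\hbar)$. Letting $N\to\infty$ and then $K\to\infty$ proves (4.6).

*Conclusion.* If $t\le\tau-K_N$, then $\ell_t\to0$ and (4.6) gives (i). If $t\ge\tau+K_N$, the integral in (4.6) equals
$$\int|a^\tau|^2\,f\circ\Phi^{t-\tau}\,ds+o(1).$$
The density $|a^\tau|^2$ is bounded in $C^1$ and is carried by an arc of bounded length. By (A4), the integral tends to $\|w\|^2\int_{\mathbb T^2}f\,dx$. Removing the cutoff on $w$ proves (ii) and (iii).

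Finally, suppose ${\rm Tr}\,A<-2$. Apply the above to $\Phi^2$ and $V^2$, treating even and odd times separately. By (4.1), $V_\kappa\psi_0$ is a coherent state up to $O(\sqrt\hbar)$, and our estimates are uniform for profiles in a bounded subset of ${\cal S}$. Passing to $\Phi^2$ halves $T_N$, and halves $\tau$ up to $O(1)$. It preserves nonlinearity by (A5), since $\Phi$ and $\Phi^2$ have the same stable line field. ∎
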